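# Spherical cubes in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a tile of surface area $O(\sqrt d)$ whose integer translates partition $\mathbb R^d$, together with a deterministic polynomial-time algorithm that finds the translate containing a given point. This answers the main open question of Hopkins, Impagliazzo, Kane, Liu and Ye. The tile comes from a version of the Kindler–O'Donnell–Rao–Wigderson rounding scheme that uses $d^{1+o(1)}$ operations rather than exponentially many. We also obtain efficient replicable mean estimation with the optimal number of samples, and polynomial-time Euclidean consistent hashing with the optimal order of exponent.

## 1. Introduction

### Previous results

A set of volume one in $\mathbb R^d$ has surface area $\Omega(\sqrt d)$, while the unit cube has area $2d$. Voronoi cells of good lattices attain the lower bound [Rog50]. Kindler, O'Donnell, Rao and Wigderson [KORW08], building on Raz [Raz11], showed that it can also be attained by a tile for the lattice $\mathbb Z^d$. Their "spherical cube" has area at most $4\pi\sqrt d$. See [AK09] for another proof, and [NR23, AIP26] for work on convex tiles.

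The same paper [KORW08] gives a random rounding $R:\mathbb R^d\to\mathbb Z^d$ with $\|R(x)-x\|_\infty\le1$ and
$$\Pr[R(x)\ne R(y)]\le2\pi\|x-y\|_2 .$$
Evaluating it takes exponential time. A randomly shifted grid is efficient, but loses a factor of order $\sqrt d$.

Hopkins, Impagliazzo, Kane, Liu and Ye [HIKLY24] proved that efficient low-area tilings are equivalent to efficient replicable mean estimation. An algorithm is *$\rho$-replicable* [ILPS22] if two runs, on independent samples and with the same internal randomness, give identical outputs with probability at least $1-\rho$. For Euclidean error $\varepsilon$, they showed that the optimal sample size is $\Theta(d^2/(\varepsilon^2\rho^2))$. Their best polynomial-time algorithm uses a tiling of Micciancio [Mic04] and needs
$$O\left(\frac{d^3}{\varepsilon^2\rho^2}\cdot\frac{\log\log d}{\log d}\right)$$
samples. They left the construction, or hardness, of efficient isoperimetric tilings as their main open question. I know of no later improvement.

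### New results

**Theorem 1 (rounding).** There is a random map $R:\mathbb R^d\to\mathbb Z^d$ that always satisfies $\|R(x)-x\|_\infty<1$ and $R(x+m)=R(x)+m$ for $m\in\mathbb Z^d$, and such that for all $x,y$,
$$\Pr[R(x)\ne R(y)]\le(\sqrt2\,\pi+o(1))\,\|x-y\|_2 .$$
Its seed consists of $d^{o(1)}$ fair bits and uniform numbers in $[0,1)$. Evaluating $R(x)$ takes $d^{1+o(1)}$ arithmetic operations, comparisons and floors in the worst case. For rational inputs and seeds, the bit complexity is polynomial.

For a bounded semialgebraic set, *surface area* means the $(d-1)$-dimensional measure of the boundary of the closure of its interior.

**Theorem 2 (an explicit tile).** There is a semialgebraic set $D\subset(-1,1)^d$, of surface area at most $(2\pi^{3/2}+o(1))\sqrt d$, whose $\mathbb Z^d$-translates partition $\mathbb R^d$. Given $d$ and a rational point, a deterministic polynomial-time algorithm finds the translate containing the point.

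Both leading constants are smaller than those of the exponential-time construction in [KORW08].

**Corollary 3 (replicability).** Let $p\in[2,\infty]$ and $\varepsilon,\rho\in(0,1)$. For distributions on $\mathbb R^d$ with covariance $\preceq I$, there is a $\rho$-replicable algorithm that estimates the mean to $\ell_p$-error $\varepsilon$ with probability at least $1-\rho$. It uses $n=O(d^{1+2/p}/(\varepsilon^2\rho^2))$ samples and $O(nd)+d^{1+o(1)}$ operations.

By the lower bounds in [HIKLY24], this sample size is optimal for $p=2$, and optimal up to logarithmic factors for $p=\infty$.

Our last result concerns *consistent hashing*. Here one partitions $\mathbb R^d$ into cells of diameter at most $1$ so that each set of diameter $1/\Gamma$ meets few cells. The previous bounds on the number of cells are:

- $O(d\log d)e^{O(d/\Gamma)}$ with exponential evaluation time [Fil24, CFJ+22];
- $\mathrm{poly}(d)e^{O(d/\Gamma^{2/3})}$ with polynomial evaluation time [FJL+25, BCF+25];
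- a lower bound of $(1+\frac1{2\Gamma})^d$ [Fil24].

Closing this gap is mentioned as an open question in [BFOSS26].

**Theorem 4 (consistent hashing).** In $\mathrm{poly}(d)$ time one can sample a polynomial-time computable map $h$ on $\mathbb R^d$ such that the following holds with probability at least $1-2^{-d}$. Every fibre of $h$ has diameter at most $1$. Simultaneously for all $\Gamma\ge1$ and all sets $S$ of diameter at most $1/\Gamma$,
$$|h(S)|\le O(d\log d)\,e^{18d/\Gamma}.$$

The constants in our running times are large. The tiles need not be convex or connected, and we do not solve the closest vector problem in any lattice.

### The idea and its sources

Bhore, Filtser, Oh, Shin and Singh [BFOSS26] cluster doubling metrics through several levels of truncated exponential shifts, a technique originating in [MPX13]. They carry all *almost-winners* of each level forward to the next. They also show that the overhead per level tends to $1$, so that it does not compound.

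We use this principle with blocks of coordinates in place of distance scales. Each block keeps a short weighted list of candidate roundings. Two blocks are merged by forming all pairs of candidates, applying truncated exponential shifts to their log-weights, and keeping a window of almost-winners. A winner is chosen only at the end.

The main new estimate is that a tapered window spanning $2J$ binary scales increases the expected squared Hellinger distance by a factor of only $1+O(J^{-2})$. Thus any $J\gg\sqrt{\log d}$ survives all $\log d$ levels.

The sine-squared weights and the use of Hellinger distance come from [Raz11, KORW08]. The final step is a form of min-hash correlated sampling [Bro97]. Merging and thinning weighted lists resembles priority sampling [DLT07] and divide-and-conquer particle methods [LJN+17]. The window is modelled on near-extremizers of Hardy's inequality.

### Conventions

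Unmarked norms are Euclidean, and $t_+=\max(t,0)$. Every $o(1)$ depends only on $d$. By padding with zero coordinates, we assume when proving Theorems 1 and 4 that $d$ is a sufficiently large power of two. Put
$$H=\log_2d,\qquad J=\lceil H^{2/3}\rceil,\qquad K=2^{26J}=d^{o(1)}.$$
Note that $H/J^2\to0$.

## 2. Thinning and merging

Let $\lambda$ interpolate $\log_2$ linearly between powers of two:
$$\lambda(2^j(1+\theta))=j+\theta\qquad(j\in\mathbb Z,\ 0\le\theta\le1).$$
Define the tent function $\tau(u)=(J-|u+3J|)_+$, supported on $[-4J,-2J]$, and put
$$S=\sum_{j\in\mathbb Z}\tau(j)^2=\frac{J(2J^2+1)}3 .$$
Fix a positive rational $c$ with $O(\log J)$ bits such that $1-J^{-2}\le\frac34c^2S\le1$. Then $c=\Theta(J^{-3/2})$. Define
$$f(t)=c\,t\,\tau(\lambda(t)),\qquad f(0)=0.$$

A *shift* is a random variable $G$ with $\Pr[G=g]=\frac34\,4^{-g}$ for $g=0,\dots,9J$. With the remaining probability $G=-\infty$, so that $2^G=0$.

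**Lemma 5 (thinning).** For all $a,a'\ge0$:

(a) $f$ is $1$-Lipschitz, $0\le f\le2^{-2J-1}$, and $f(2^Ga)=0$ whenever $a\le2^{-13J}$.

(b) $\mathbb E\,(f(2^Ga)-f(2^Ga'))^2\le(1+18J^{-2})(a-a')^2$.

(c) $\mathbb E f(2^Ga)^2\le a^2$. If $2^{-11J}\le a\le2^{-4J}$, then also $\mathbb E f(2^Ga)^2\ge(1-2J^{-2})a^2$.

(d) $\mathbb E\big[f(2^Ga)^2\,\mathbf 1\{f(2^Ga)<2^{-5J}\}\big]\le3J^{-3}a^2$.

*Proof.* Write $\tau_j=\tau(j)$. Since $\sum_j(\tau_{j+1}-\tau_j)^2=2J$, every real $s$ satisfies
$$\sum_{j\in\mathbb Z}\big((1-s)\tau_j+s\tau_{j+1}\big)^2=S+2Js(s-1).\tag{1}$$
If $\lambda(t)=j+\theta$ with $0<\theta<1$, then $t\lambda'(t)=1+\theta$. Hence
$$f'(t)=c\big((1-s)\tau_j+s\tau_{j+1}\big),\qquad s=1+2\theta\in[1,3].\tag{2}$$

(a) We have $|f'|\le c(J+3)\le1$ and $f\le cJ\,2^{-2J}\le2^{-2J-1}$. Also $f$ vanishes on $[0,2^{-4J}]$, and $G\le9J$.

(b) Multiplying $a$ by $2^g$ does not change $\theta$. By (1) and (2), for almost every $a$,
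$$\mathbb E\Big(\frac{d}{da}f(2^Ga)\Big)^2=\frac34\sum_{g=0}^{9J}f'(2^ga)^2\le\frac34c^2(S+12J)\le1+18J^{-2}.$$
Integrate between $a$ and $a'$ and apply Cauchy–Schwarz.

(c) For $a>0$,
$$\mathbb E f(2^Ga)^2=\frac34c^2a^2\sum_{g=0}^{9J}\tau(\lambda(a)+g)^2.\tag{3}$$
By (1), with $s$ the fractional part of $\lambda(a)$, the sum over all $g\in\mathbb Z$ lies in $[S-J/2,S]$. In the stated range of $a$, the terms with $g\notin[0,9J]$ vanish.

(d) If $0<f(t)<2^{-5J}$, then $t>2^{-4J}$, so $0<\tau(\lambda(t))<2^{-J}/c<1$. At most two terms of (3) are of this kind. They contribute at most $2a^2/S\le 3J^{-3}a^2$. ∎

We normalize vectors with the rational map
$$N(b)=\frac{2b}{1+\|b\|^2},\qquad\text{which satisfies}\qquad\|N(b)\|^2=1-\left(\frac{1-\|b\|^2}{1+\|b\|^2}\right)^2\le1.$$

**Lemma 6 (merging).** For vectors $b_1,b_1'$ of one dimension and $b_2,b_2'$ of another,
$$\|N(b_1)\otimes N(b_2)-N(b_1')\otimes N(b_2')\|^2\le\sum_{i=1}^2\frac{4\|b_i-b_i'\|^2}{(1+\|b_i\|^2)(1+\|b_i'\|^2)}.$$

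*Proof.* Append the coordinate $(1-\|b\|^2)/(1+\|b\|^2)$ to $N(b)$. This gives a unit vector $\widetilde N(b)$, the inverse stereographic image of $b$. Let $c_i=\langle\widetilde N(b_i),\widetilde N(b_i')\rangle$. Direct expansion shows that the $i$th term on the right equals $2-2c_i$.

Replacing $N$ by $\widetilde N$ can only increase the left side, which then equals $2-2c_1c_2$. This is at most $(2-2c_1)+(2-2c_2)$, because $(1-c_1)(1-c_2)\ge0$. ∎

## 3. The rounding scheme

Place the $d$ coordinates at the leaves of a complete binary tree of height $H$. Each node $v$ has a finite set of *labels* and a nonnegative vector $b_v(x)$ indexed by them. Its entries should be thought of as square roots of probabilities.

**Leaves.** Divide $[0,\frac12]$ into $J$ equal intervals. At each breakpoint, approximate $\tan(\pi t/2)$ within $J^{-2}$ by a multiple of $J^{-3}$, exactly at the two ends. Let $u:[0,\frac12]\to[0,1]$ be the linear interpolation. For $t\in\mathbb R$, write $u=u(\operatorname{dist}(t,\mathbb Z))$ and set
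$$\gamma_0(t)=\frac{2u}{1+u^2},\qquad\gamma_1(t)=\frac{1-u^2}{1+u^2}.$$
These approximate $|\sin\pi t|$ and $|\cos\pi t|$. The vector $(\gamma_0,\gamma_1)$ has norm $1$ and speed $2|u'|/(1+u^2)\le\pi+O(1/J)$. Moreover, $\gamma_s(t)=0$ whenever $t+s/2\in\mathbb Z$.

A label of leaf $i$ is a string of $4J+3$ bits. If its first bit is $s$, its entry in $b_i(x)$ is $2^{-2J-1}\gamma_s(x_i)$. Thus $b_i(x)$ is a unit vector, and it is $(\pi+o(1))$-Lipschitz in $x_i$.

**Internal nodes.** A label of a node $v$ with children $v',v''$ is the concatenation of a label of $v'$ and a label of $v''$. Each label $z$ has a shift $G_z$ that does not depend on $x$. Put
$$a_v(x)=N(b_{v'}(x))\otimes N(b_{v''}(x)),\qquad b_{v,z}(x)=f\big(2^{G_z}a_{v,z}(x)\big).$$
All entries of every $b_v$ are at most $2^{-2J-1}$. Hence all entries of every $a_v$ are at most $2^{-4J}$.

Call $z$ *eligible* at $x$ if $a_{v,z}(x)>2^{-13J}$. Since $\|a_v(x)\|\le1$, at most $K$ labels are eligible. By Lemma 5(a), **every $b_v(x)$ has at most $K$ nonzero entries, whatever the shifts are.**

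Write $b(x)$ for the vector at the root. A root label $z$ determines $s(z)\in\{0,1\}^d$, the first bits of its leaf labels. Since $f(0)=0$,
$$b_z(x)=0\quad\text{whenever }x_i+s_i(z)/2\in\mathbb Z\text{ for some }i.\tag{4}$$

**Generating the shifts.** Choose $q=2\cdot3^t\in[H^3,3H^3]$. Let $\mathbb F=\mathbb F_{2^q}$, represented by the irreducible polynomial $X^q+X^{q/2}+1$. For $\alpha\in\mathbb F$, the *fingerprint* of a bit string $z$ is $\mathrm{fp}_\alpha(z)=\sum_iz_i\alpha^i$. Labels have at most $d^2$ bits. So, for uniform $\alpha$, two distinct labels of one node have equal fingerprints with probability at most $d^22^{-q}$.

For each height $j\ge1$, independently choose a uniform $\alpha_j\in\mathbb F$ and a uniform polynomial $P_j$ over $\mathbb F$ of degree less than $K$. For a label $z$ at height $j$, read the first $9J+1$ pairs of bits of $P_j(\mathrm{fp}_{\alpha_j}(z))$. Let $G_z$ be the number of leading pairs $00$, or $-\infty$ if all pairs are $00$.

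Each $G_z$ has exactly the law of a shift. Given $\alpha_j$, any $K$ labels with distinct fingerprints have independent shifts. All nodes of one height share the same seed.

**The final race.** Choose one more uniform $\alpha_*\in\mathbb F$, and group the root labels by their fingerprints under $\alpha_*$. For $\xi\in\mathbb F$ put
$$e_\xi(x)=\Big(2\max_zb_z(x)-\sum_zb_z(x)\Big)_+,$$
where $z$ ranges over the group of $\xi$; an empty group gets $0$. This resolves fingerprint collisions continuously. If a group has just one nonzero entry, then $e_\xi(x)$ equals that entry. Whenever $e_\xi(x)>0$, the maximizing label is unique, and we call it the *owner* of $\xi$ at $x$. Add a fallback index $\perp$ with $e_\perp(x)=d^{-1/2}$.

Let $n(\xi)\in\{0,1\}^{2Kq}$ be the binary representation of $(1,\xi,\dots,\xi^{2K-1})$. Independently choose uniform $\theta\in[0,1)^{2Kq}$ and uniform $U_\perp,\theta_0\in[0,1)$. Define the *clocks*
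$$U_\xi=\langle n(\xi),\theta\rangle\bmod1 .$$
By the Vandermonde determinant, any $2K$ of the vectors $n(\xi)$ are linearly independent over $\mathbb F_2$, and hence over $\mathbb Q$. An integer matrix of full row rank maps the uniform measure on a torus to the uniform measure. So any $2K$ of the clocks $U_\xi$ are independent and uniform.

The *winner* at $x$ is the index $i$ that minimizes $U_i/e_i(x)^2$ among indices with $e_i(x)>0$. Ties are broken in a fixed order. Output
$$R(x)=\begin{cases}\lfloor x+s(z)/2\rfloor&\text{if the winner lies in }\mathbb F\text{ and has owner }z,\\ \lfloor x+\theta_0(1,\dots,1)\rfloor&\text{if the winner is }\perp.\end{cases}$$
Clearly $\|R(x)-x\|_\infty<1$. All the weights are $\mathbb Z^d$-periodic, so $R(x+m)=R(x)+m$.

**Cost.** The seed has $O(HKq)=d^{o(1)}$ components. Each node examines at most $K^2$ pairs of labels. The cost per pair is $2^{O(J)}$ times the number of leaves below the node. The total is $d\,2^{O(J)}=d^{1+o(1)}$.

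For rational $x$, keep a common denominator $Q_v$ for the entries of $b_v$. The function $f$ is piecewise quadratic, and its coefficients have $O(J)$ bits over a common denominator. The formulas therefore give $Q_v\le2^{O(J)}Q_{v'}^4Q_{v''}^4$. Over $H$ levels the bit lengths grow by a factor $O(8^HJ)$, which is polynomial in $d$.

## 4. Proof of Theorem 1

Fix $x,y$ and put $r=\|x-y\|$. Call an entry *light* if it is less than $2^{-5J}$. Call a vector $b$ *good* if $|\|b\|^2-1|\le7J^{-2}$ and the squares of its light entries sum to at most $J^{-2}$.

Let $\mathcal G$ be the event that all vectors $b_v(x)$ and $b_v(y)$ are good, and that $\mathrm{fp}_{\alpha_*}$ is injective on the union of the supports of $b(x)$ and $b(y)$. This event depends only on the *discrete seed*, meaning all the $\alpha_j$, the $P_j$ and $\alpha_*$.

**Lemma 7.** $\Pr[\mathcal G^c]\le\delta:=2^{-H^3/2}$.

*Proof.* Leaf vectors are good: they have norm $1$, and their light entries contribute at most $2^{4J+3}2^{-10J}$.

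Fix an internal node $v$ and one of the two points. Condition on the seeds of all lower heights, and suppose both children are good. For either child vector $b$, the coordinates of $N(b)$ at which $b$ is not light have total squared mass at least
$$1-49J^{-4}-(1+o(1))J^{-2}\ge1-2J^{-2}.$$
Each such coordinate is at least $2^{-5J-1}$. Hence the entries of $a_v$ in $[2^{-11J},2^{-4J}]$ have total squared mass at least $1-4J^{-2}$.

Except with probability $K^2d^22^{-q}$, the eligible labels have distinct fingerprints, and then their shifts are independent. By Lemma 5(c), $\|b_v\|^2$ has mean in $[1-6J^{-2},1]$. By Lemma 5(d), the contribution of its light entries has mean at most $3J^{-3}$.

Both quantities are sums of independent terms in $[0,2^{-4J}]$, with mean at most $1$. By Bernstein's inequality, each deviates from its mean by more than $\frac12J^{-2}$ with probability at most $2\exp(-2^{4J}/(12J^4))$. If neither does, $b_v$ is good.

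Take a union bound over the nodes and the two points, and add $4K^2d^22^{-q}$ for collisions under $\alpha_*$. Since $q\ge H^3$ and $2^{4J}/J^4\gg H^3$, the total is at most $\delta$. ∎

**Lemma 8.** Let $\Lambda=2^{H^2}$. For every seed, $b$ is $\Lambda$-Lipschitz. Moreover,
$$\mathbb E\|b(x)-b(y)\|^2\le(\pi+o(1))^2r^2.$$

*Proof.* Let $X_j=\sum_v\|b_v(x)-b_v(y)\|^2$, summed over the nodes of height $j$. Then $X_0\le(\pi+o(1))^2r^2$. Lemmas 5(a) and 6 give $X_j\le2^{18J+2}X_{j-1}$ for every seed. So $X_j\le\Lambda^2r^2$ for all $j\le H$.

On $\mathcal G$, the coefficients in Lemma 6 are $1+O(J^{-2})$. They are always at most $4$. Summing over the nodes of height $j$,
$$\mathbb E\sum_v\|a_v(x)-a_v(y)\|^2\le(1+O(J^{-2}))\,\mathbb EX_{j-1}+4\delta\Lambda^2r^2 .$$
These vectors $a_v$ are independent of the seed at height $j$. Apply Lemma 5(b) to each label, which needs only the marginal law of its shift. We obtain
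$$\mathbb EX_j\le(1+O(J^{-2}))\,\mathbb EX_{j-1}+5\delta\Lambda^2r^2.$$
The claim follows because $H/J^2\to0$ and $H\delta\Lambda^2\to0$. ∎

**Lemma 9 (the race).** Let $e,e'$ be nonnegative vectors on a finite index set, with $e_\perp=e'_\perp=d^{-1/2}$. Run both races with the same independent uniform clocks. The winners differ with probability at most
$$\sqrt2\,\|e\|^2\|e'\|\,\|e-e'\|\cdot\min(d^2,\mu^{-2}),$$
where $\mu=\min\big(\|e\|^2-2\|e\|_\infty^2,\ \|e'\|^2-2\|e'\|_\infty^2\big)_+$.

*Proof.* Put $p_i=e_i^2$ and $p_i'=e_i'^2$. Almost surely all clocks are positive and neither race has a tie. Consider the affine functions
$$\sigma\mapsto\frac{(1-\sigma)p_i+\sigma p_i'}{U_i},\qquad\sigma\in[0,1].$$
If the winners differ, the upper envelope has a breakpoint, where two different functions attain the positive maximum. Call their indices $i,j$. The two functions are not proportional, so $\Delta_{ij}=p_ip_j'-p_jp_i'\ne0$.

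Let $(s,t)$ be $(1-\sigma,\sigma)$ divided by the value of this maximum. Then
$$U_i=sp_i+tp_i',\qquad U_j=sp_j+tp_j',\qquad U_l\ge sp_l+tp_l'\quad\text{for all }l.$$
Taking $l=\perp$ shows that $s+t\le d$.

Change variables from $(U_i,U_j)$ to $(s,t)$, with Jacobian $|\Delta_{ij}|$. The conditions on the other clocks hold with probability at most $e^{-\mu(s+t)}$. So the pair $\{i,j\}$ contributes at most $|\Delta_{ij}|\min(d^2,\mu^{-2})$.

Finally, $\Delta_{ij}=(e_ie_j'-e_je_i')(e_ie_j'+e_je_i')$. Lagrange's identity gives
$$\sum_{i<j}(e_ie_j'-e_je_i')^2=\|e\|^2\|e'\|^2-\langle e,e'\rangle^2\le\|e\|^2\|e-e'\|^2.$$
Also $\sum_{i<j}(e_ie_j'+e_je_i')^2\le2\|e\|^2\|e'\|^2$. Apply Cauchy–Schwarz to $\sum_{i<j}|\Delta_{ij}|$. ∎

**Completing the proof.** Each $e_\xi$ is the maximum of $0$ and some linear forms, with coefficients $\pm1$, in the entries of its group. Hence, for every seed and any two points,
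$$\|e(x)-e(y)\|\le\|b(x)-b(y)\|_1\le\sqrt{2K}\,\Lambda\|x-y\|.\tag{5}$$
Also $\|e(x)\|^2\le K+1$. There are three ways to have $R(x)\ne R(y)$.

*Case 1: the winners differ.* Condition on the discrete seed. At most $2K$ field elements have positive weight at $x$ or $y$, so Lemma 9 applies.

On $\mathcal G$, we have $\|e(x)-e(y)\|=\|b(x)-b(y)\|$, while $\|e(x)\|$, $\|e(y)\|$ and $\mu$ are all $1+o(1)$. Off $\mathcal G$, the bound of Lemma 9 is at most $d^3\Lambda r$, by (5). By Lemmas 7 and 8, this case has probability at most
$$(\sqrt2+o(1))\,\mathbb E\|b(x)-b(y)\|+\delta d^3\Lambda r\le(\sqrt2\pi+o(1))\,r.$$

*Case 2: both winners are $\perp$.* By Lemma 7,
$$\Pr[\perp\text{ wins at }x]\le\delta+\int_0^1e^{-d(1-7J^{-2})t}\,dt\le\frac2d.\tag{6}$$
The independent number $\theta_0$ separates $x$ and $y$ with probability at most $\|x-y\|_1\le\sqrt d\,r$. So this case contributes at most $2r/\sqrt d$.

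*Case 3: both winners are the same $\xi\in\mathbb F$.* Suppose $e_\xi$ is positive on the whole segment $[x,y]$. By continuity its owner $z$ is constant there, and $b_z$ is positive there. By (4), $\lfloor\cdot+s(z)/2\rfloor$ is constant on the segment, so $R(x)=R(y)$.

Otherwise $e_\xi$ vanishes somewhere on the segment, and (5) gives $e_\xi(x)^2\le2K\Lambda^2r^2$. To beat $\perp$, the index $\xi$ needs $U_\xi\le d\,e_\xi(x)^2$. At most $K$ field elements have positive weight at $x$, so this case contributes at most $2dK^2\Lambda^2r^2$.

Altogether,
$$\Pr[R(x)\ne R(y)]\le(\sqrt2\pi+o(1))\,r+2dK^2\Lambda^2r^2 .$$
Divide $[x,y]$ into $n$ equal pieces, apply this bound to each piece, and let $n\to\infty$. The quadratic term disappears. ∎

## 5. The deterministic tile and replicable estimation

### Proof of Theorem 2

The seed is short enough that the point itself can supply it.

Let $k=d^{o(1)}$ be the number of seed components in Theorem 1 for dimension $d$, and restrict that scheme to $\mathbb R^{d-k}$. For bounded $d$, use the cube instead. A vector $\omega\in\mathbb R^k$ specifies a seed. A real component is the fractional part of the corresponding $\omega_i$. A bit records whether that fractional part is at least $\frac12$. Define
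$$T(x,\omega)=(R_\omega(x),\lfloor\omega\rfloor),\qquad D=T^{-1}(0).$$
The map $T$ is computable in deterministic polynomial time and commutes with integer translations. Thus the translates of $D\subset(-1,1)^d$ partition $\mathbb R^d$, and every point $w$ lies in $D+T(w)$.

On a bounded set, the algorithm makes finitely many comparisons between rational functions. So $D$ is semialgebraic. Let $\Omega$ be the closure of its interior, which differs from $D$ by a null set. By semialgebraic stratification, $\partial\Omega$ has finite area. Outside a set of area zero, it is a smooth hypersurface with $\Omega$ on exactly one side. Let $\nu$ be its unit normal.

We use the covariogram formula for sets of finite perimeter [Gal11]: for every vector $v$,
$$\int_{\partial\Omega}|\langle\nu,v\rangle|=2\lim_{t\downarrow0}\frac{\operatorname{vol}(\Omega\setminus(\Omega-tv))}t.$$
The condition $T(w)\ne T(w+tv)$ is periodic in $w$, and $D$ is a fundamental domain. Therefore, for $w$ uniform in $[0,1)^d$,
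$$\int_{\partial\Omega}|\langle\nu,v\rangle|=2\lim_{t\downarrow0}\frac{\Pr[T(w)\ne T(w+tv)]}t.\tag{7}$$

*The first $d-k$ coordinates.* Let $\nu_x$ be the part of $\nu$ in these coordinates. For $v$ supported on them, Theorem 1 bounds (7) by $(2\sqrt2\pi+o(1))\|v\|$. Average over a standard Gaussian $v\in\mathbb R^{d-k}$. Since $\mathbb E|\langle\nu_x,v\rangle|=\sqrt{2/\pi}\,\|\nu_x\|$ and $\mathbb E\|v\|\le\sqrt d$, we get
$$\int_{\partial\Omega}\|\nu_x\|\le(2\pi^{3/2}+o(1))\sqrt d.$$

*The seed coordinates.* For a coordinate direction, (7) is at most twice the mean number of discontinuities of $T$ per unit length along lines in that direction.

- For a bit, there are at most $2$ discontinuities.
- For $U_\perp$ or a component of $\theta$, the weights stay fixed. Each of the at most $K+1$ competing clocks is piecewise affine with at most two pieces. Each pair changes order $O(1)$ times, giving $O(K^2)$ discontinuities.
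- For $\theta_0$, there are at most $1+d\cdot\mathbf 1\{\perp\text{ wins}\}$ discontinuities. By (6), the mean is at most $3$.

Since $1\le\|\nu_x\|+\sum_{i>d-k}|\nu_i|$, the area of $\partial\Omega$ is at most
$$(2\pi^{3/2}+o(1))\sqrt d+O(kK^2).$$
The last term is $d^{o(1)}$. ∎

### Proof of Corollary 3

Let $C\ge1$ bound the constant in Theorem 1 for all $d$. Put $\eta=\varepsilon/(2d^{1/p})$ and $n=\lceil2C^2d/(\eta^2\rho^2)\rceil$. Compute the empirical mean $\hat\mu$ of $n$ samples and output $\eta R(\hat\mu/\eta)$.

Two independent empirical means satisfy $\mathbb E\|\hat\mu-\hat\mu'\|^2\le2d/n$. So their outputs differ with probability at most $C\sqrt{2d/n}/\eta\le\rho$.

Rounding adds $\ell_p$-error at most $\eta d^{1/p}=\varepsilon/2$. For the true mean $\mu$, Markov's inequality gives
$$\Pr[\|\hat\mu-\mu\|_p>\varepsilon/2]\le\Pr[\|\hat\mu-\mu\|_2>\eta]\le\frac d{n\eta^2}\le\rho .\qquad∎$$

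## 6. Proof of Theorem 4

We now need to control whole balls. We use the same merging scheme, but without normalization and with a log-concave window. Log-concavity turns an infinitesimal estimate into an estimate at every radius.

Apart from $d$, $H$ and the tree, the notation in this section is new. We construct cells of diameter at most $\sqrt d$ such that every ball of radius $r\le\sqrt d$ meets $O(d\log d)e^{9r\sqrt d}$ cells. Rescaling and undoing the padding then give the theorem.

Put $L=d^{10}$, $m=2L$ and $A=\ln L$. Let $k=C_0dH$ for a large even constant $C_0$, and let $M=64k$.

We use two standard results.

- **Prékopa's theorem** [Pré73]. Integrating out some variables of a log-concave function leaves a log-concave function.
- **A tail bound** [BR94, Lemma 2.3]. If $k\ge4$ is even and $X$ is a sum of $k$-wise independent variables in $[0,1]$, then $\Pr[|X-\mathbb EX|\ge a]\le8\big((k\,\mathbb EX+k^2)/a^2\big)^{k/2}$.

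By rescaling the tail bound, if the terms lie in $[0,\beta]$, $\mathbb EX\le\mu$, $\epsilon\le1$ and $\epsilon^2\mu\ge8k\beta$, then
$$\Pr[|X-\mathbb EX|\ge\epsilon\mu]\le8\cdot2^{-k}.\tag{8}$$

### 6.1 Weights and algorithm

With $c=(A^2+A^3/3)^{-1}$, define
$$\varphi(T)=\begin{cases}cA^2/L&0\le T\le L,\\ c\ln^2(L^2/T)/T&L\le T\le L^2,\\0&L^2\le T\le\infty.\end{cases}$$
This function is Lipschitz and nonincreasing, with $\varphi\le1/L$ and $\int_0^\infty\varphi=1$. The function $t\mapsto\ln\varphi(e^t)$ is concave. Substituting $s=\ln(L^2/T)$ gives
$$\kappa:=\int_0^{L^2}\frac{T^2\varphi'(T)^2}{\varphi(T)}\,dT=c\int_0^A(s+2)^2\,ds\le1+\frac4A .$$
In particular, $\kappa^H\le e^{0.4/\ln 2}<2$.

Let $I_v$ be the set of coordinates below node $v$. The labels of $v$ are the points of $(\frac1m\mathbb Z)^{I_v}$. At leaf $i$, put
$$w_z(x)=\frac2m\cos^2(\pi(x_i-z))\,\mathbf 1\{|x_i-z|\le\tfrac12\}.$$
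These weights are at most $1/L$ and sum to $1$. At an internal node, the label $z=(z',z'')$ has a uniform clock $U_z\in(0,1]$, and we put
$$p_z=w_{z'}w_{z''},\qquad w_z=\varphi(U_z/p_z).$$
Always $p_z\le L^{-2}$. For any $0<p\le L^{-2}$ and any function $g\ge0$ vanishing on $[L^2,\infty]$,
$$\mathbb E\,g(U/p)=p\int_0^\infty g.\tag{9}$$
Each root label also has a second uniform clock $V_z$.

Every clock has the form $(i-\xi)/L^6$, with $i$ uniform in $\{1,\dots,L^6\}$ and $\xi$ uniform in $[0,1)$. At each node, the integers $i$ come from a $k$-wise independent function of $z$ modulo $d$. These functions, and the one for the $V_z$, are mutually independent. Random polynomials over a finite field provide them with $\mathrm{poly}(d)$ bits and time. The numbers $\xi$ are fully independent and are used only in the analysis.

In every use of (8) below, the relevant labels lie in a cube of side less than $d$. Their clocks are therefore $k$-wise independent.

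**The algorithm** computes discrete lower bounds $\hat w_z$ on the weights. Given $x$, let $Q$ be the half-open grid cube of side $1/m$ that contains it. To *round down* a number means to replace it by a nonnegative multiple of $L^{-3}$ that is no larger and differs by at most $2L^{-3}$. This is done with fixed tables of polynomial size, the same for every $Q$ up to translation.

1. At a leaf, let $\hat w_z$ be $\inf_Qw_z$, rounded down.
2. At an internal node, put $\hat p_z=\hat w_{z'}\hat w_{z''}$. Let $\hat w_z$ be $\varphi(\lceil U_z/\hat p_z\rceil)$, rounded down. Store only the nonzero entries, and abort if there are more than $4L^2$.
3. Output as $h(x)$ the lexicographically first root label with $V_z\le M\hat w_z$. Abort if there is none.

Since $\hat p_z$ and $M\hat w_z$ are multiples of $L^{-6}$, the algorithm needs only the integer part $i$ of each clock. It runs in polynomial time and commutes with translations by $d\mathbb Z^d$.

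By monotonicity of $\varphi$, we have $\hat w_z\le w_z(x)$ at every node. In particular, $h(x)=z$ implies $w_z(x)>0$, and hence $\|x-z\|_\infty\le\frac12$. So the cells have diameter at most $\sqrt d$.

**Lemma 10.** With probability at least $1-2^{-d-1}$, the algorithm aborts at no point, and $\sum_zw_z(x)\ge\frac12$ at every node for every $x$.

*Proof.* Fix $Q$ and let $Z_v=\sum_z\hat w_z$ at node $v$. Each leaf weight is $(2\pi/m)$-Lipschitz, so at a leaf $Z_v=1-O(1/L)$.

At an internal node, condition on the children. Then $\mathbb E\hat w_z$ equals $\hat p_z$ times the sum of the rounded values of $\varphi(1),\dots,\varphi(L^2)$. This sum lies in $[1-3/L,1]$.

Suppose $Z_{v'}Z_{v''}\le2$. Applying (8) with $\mu=2$, $\beta=1/L$ and $\epsilon=d^{-2}/4$ gives $|Z_v-Z_{v'}Z_{v''}|\le d^{-2}$. A nonzero entry requires $U_z\le L^2\hat p_z$, so the expected list size is at most $2L^2$. By (8), the list size is at most $4L^2$.

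By induction, outside an event of probability $O(d2^{-k})$, all lists are short and every node satisfies
$$|\ln Z_v|\le2(2|I_v|-1)d^{-2}\le4/d .$$
The number of labels qualifying in step 3 then has mean in $[M/2,2M]$. By (8) with $\mu=2M$, $\beta=1$ and $\epsilon=\frac14$, it is zero with probability at most $8\cdot2^{-k}$.

Modulo $d$ there are $(md)^d=2^{O(dH)}$ cubes $Q$. A union bound completes the proof if $C_0$ is large enough. ∎

### 6.2 The expected weight near a ball

For a ball $B=B(x,r)$, put
$$W(B)=\sum_z\sup_{y\in B}w_z(y),$$
where the sum is over root labels.

**Lemma 11.** $\mathbb E\,W(B)\le2e^{9r\sqrt d}$.

*Proof.* Let $w$ be the weight of the root label $0$. It depends on $d-1$ independent clocks, one at each internal node. Each $w_z$ has the law of $w(\cdot-z)$.

We first estimate the gradient. Let $w_v$ be the weight of label $0$ at node $v$, and define
$$m_v=\mathbb E\int w_v,\qquad F_v=\frac1{m_v}\,\mathbb E\int_{\{w_v>0\}}\frac{\|\nabla w_v\|^2}{w_v},$$
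with integrals over $\mathbb R^{I_v}$. At a leaf, $m_v=1/m$ and $F_v=4\pi^2$.

At an internal node, write $p=w_{v'}w_{v''}$ and $T=U/p$. Then $\nabla w_v=-T\varphi'(T)\nabla p/p$ almost everywhere on $\{p>0\}$. By (9), averaging over $U$ turns $w_v$ into $p$, and turns $\|\nabla w_v\|^2/w_v$ into $\kappa\|\nabla p\|^2/p$. The children use disjoint coordinates and independent clocks. Hence
$$m_v=m_{v'}m_{v''},\qquad F_v=\kappa(F_{v'}+F_{v''}).$$
At the root, $m_v=m^{-d}$ and $F_v=4\pi^2d\kappa^H\le8\pi^2d$. Cauchy–Schwarz gives
$$\mathbb E\int\|\nabla w\|\le9\sqrt d\,m^{-d}.\tag{10}$$

Next, write the clocks as $e^{t_v}$. Then $\ln w$ is jointly concave in the point $y$ and the vector $t$. Indeed, the leaf weights are log-concave. At an internal node, $\ln w_v$ is a concave nonincreasing function of the convex expression $t_v-\ln w_{v'}-\ln w_{v''}$.

Partial maximization over the convex set $\{(x,y,r):\|y-x\|\le r\}$ preserves log-concavity. By Prékopa's theorem,
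$$\Phi_n(r)=\int_{[-n,0]^{d-1}}\int_{\mathbb R^d}\Big(\sup_{y\in B(x,r)}w(y;t)\Big)\,e^{\sum_vt_v}\,dx\,dt$$
is log-concave for $r\ge0$.

For $t\in[-n,0]^{d-1}$, the functions $w(\cdot;t)$ are uniformly Lipschitz and supported in a unit cube. At a point of differentiability, $r^{-1}(\sup_{B(x,r)}w-w(x))\to\|\nabla w(x)\|$ as $r\downarrow0$. Dominated convergence and (10) give $\Phi_n'(0+)\le9\sqrt d\,m^{-d}$. So, for $n$ large enough that $\Phi_n(0)>0$, log-concavity yields
$$\Phi_n(r)\le\Phi_n(0)\exp\left(\frac{9r\sqrt d\,m^{-d}}{\Phi_n(0)}\right).$$

Let $n\to\infty$, so that $\Phi_n(0)\to m^{-d}$. With $g_r(x)=\mathbb E\sup_{B(x,r)}w$, monotone convergence gives $\int g_r\le m^{-d}e^{9r\sqrt d}$. Finally, compare each term of the sum with an integral over a cube of side $1/m$:
$$\mathbb E\,W(B)=\sum_zg_r(x-z)\le m^d\int g_{r+\sqrt d/m}\le e^{9r\sqrt d+9d/m}\le2e^{9r\sqrt d}.\qquad∎$$

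### 6.3 All balls simultaneously

Fix $B=B(x,r)$ with $r\le2\sqrt d$. Expose the clocks $U$ one node at a time, children before parents. Let $W_j$ be the conditional expectation of $W(B)$ after $j$ nodes. We show that no single clock has much influence.

Let $v$ be the $j$th node, and condition on the earlier nodes. For a function $g:\mathbb R^{I_v}\to[0,1/L]$, define $\Psi(g)$ in three steps:

1. Fix the coordinates of a root label outside $I_v$, and compute its weight with $g$ in place of the weight at $v$.
2. Take the supremum over $B$, and then the expectation over the unexposed clocks.
3. Sum over all choices of the outside coordinates.

The clocks at the ancestors of $v$ are unexposed and uniform, and each root label uses just one clock per node. So $\Psi$ does not depend on the label at $v$, and
$$W_j=\sum_\zeta\Psi(w_\zeta),$$
where $\zeta$ ranges over the labels of $v$. The term of $\zeta$ depends only on $U_\zeta$.

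The functional $\Psi$ has three properties.

- *It is monotone in $g$,* because $\varphi$ is nonincreasing.
- *For constants $a\in[0,1/L]$, we have $\Psi(a)=aL\,\Psi(1/L)$.* This is clear if $v$ is the root. Otherwise, the parent's weight is $\varphi((U/a)/w')$, where $w'\le1/L$ is the sibling's weight. It depends on $(U,a)$ only through $U/a$, and it vanishes identically if $U/a\ge L$. On $[0,L]$, the variable $U/a$ has constant density $a$.
- *$\Psi(g)\ge\Psi(a)$ for the constant $a=g(x_{I_v})$.* This holds because resetting the $I_v$-coordinates of a point of $B$ to those of $x$ keeps it in $B$.

Suppose both children of $v$ have total weight at least $\frac12$ at $x$. This condition is determined by the exposed clocks, and it holds on the event of Lemma 10. The last two properties and (9) give
$$W_{j-1}=\sum_\zeta\mathbb E\,\Psi(w_\zeta)\ge L\,\Psi(1/L)\sum_\zeta p_\zeta(x)\ge\frac L4\,\Psi(1/L).$$
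By monotonicity, every term $\Psi(w_\zeta)$ is at most $\Psi(1/L)\le4W_{j-1}/L$.

Apply (8) with $\mu=W_{j-1}$, $\beta=4W_{j-1}/L$ and $\epsilon=1/d$. It gives $W_j\le(1+1/d)W_{j-1}$, except with probability $8\cdot2^{-k}$. Thus, on the event of Lemma 10 and outside an event of probability $8d\,2^{-k}$,
$$W(B)\le e\cdot\mathbb E\,W(B)\le6e^{9r\sqrt d}.$$

Every $z\in h(B)$ satisfies $V_z\le M\sup_Bw_z$. Given the clocks $U$, the expected number of such labels is at most $M\,W(B)$. One more application of (8) gives
$$|h(B)|\le12M\,e^{9r\sqrt d},$$
except with a further probability $8\cdot2^{-k}$.

Take a union bound over centres in $(\frac1m\mathbb Z)^d\cap[0,d]^d$ and radii that are multiples of $1/\sqrt d$ up to $2\sqrt d$. There are $2^{O(dH)}$ such balls. For large $C_0$, the total failure probability, including that of Lemma 10, is at most $2^{-d}$.

Up to translation by $d\mathbb Z^d$, every ball of radius $r\le\sqrt d$ lies in one of these balls of radius at most $r+2/\sqrt d$. It therefore meets at most
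$$12e^{18}M\,e^{9r\sqrt d}=O(d\log d)\,e^{9r\sqrt d}$$
cells. ∎
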